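\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\allowdisplaybreaks

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dnorm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
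\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Normality of reciprocal Carlitz zeta values]{Normality of reciprocal Carlitz zeta values and related special values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Normal numbers, Carlitz zeta values, Carlitz period, products of random matrices}
\subjclass[2020]{Primary 11K16, 11M38; Secondary 11G09, 11F52, 37A44}

\begin{abstract}
A Laurent series over a finite field is normal if all blocks of digits of a given length occur in it with the same frequency. We prove that, over $\FF_2[\theta]$, the reciprocal of the Carlitz zeta value $\zeta(n)$ is normal if and only if $n$ is odd and $n\geq 3$. Over $\FF_q[\theta]$, for every $q$, we prove that infinitely many reciprocal zeta values, powers of a gamma value and CM values of Eisenstein series are normal in the Laurent series fields over $\FF_p$ in which they lie. It follows that Laurent series of polynomial complexity, and those of zero entropy, are not closed under multiplication.
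\end{abstract}

\maketitle

\section{Introduction}

\subsection{Classical setting and motivation}
A real number is \textit{normal} in a given base if, for each $m\geq 1$, all blocks of $m$ digits occur in its expansion with the same asymptotic frequency. Borel \cite{Bor09} proved that almost every number is normal. Explicit examples are known, such as those of Champernowne \cite{Cha33} and of Bailey and Crandall \cite{BC02}, but they are built for the purpose (see \cite{Bug12} for a survey). For the classical constants, such as $\pi$, $1/\zeta(2)$, $\zeta(3)$ or $\Gamma(1/4)$, both of the following questions are open in every base:
\begin{enumerate}
\item Does every block of digits occur in the expansion?
\item Is the constant normal?
\end{enumerate}
These constants have counterparts in positive characteristic, for which the same questions can be asked. Our aim is to answer both of them affirmatively for several infinite families of such counterparts.

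\subsection{Carlitz zeta values}
Fix a prime $p$ and a power $q$ of $p$. Write $A:=\FF_q[\theta]$, $K:=\FF_q(\theta)$ and $K_\infty:=\FF_q((1/\theta))$, and let $A_+$ be the set of monic elements of $A$. Carlitz \cite{Car35} introduced the \textit{zeta values} and the \textit{period}
\[
\zeta(n):=\sum_{a\in A_+}\frac{1}{a^n}\quad(n\geq1),\qquad
\tilde\pi:=\theta(-\theta)^{1/(q-1)}\,\Pi_q,\quad \Pi_q:=\prod_{i\geq1}\bigl(1-\theta^{1-q^i}\bigr)^{-1},
\]
and proved that $\zeta(n)/\tilde\pi^n\in K^\times$ when $q-1$ divides $n$.

The \textit{digits} of a series $\alpha\in\FF_p((y))$ are its coefficients, and we write $\alpha[n]$ for the coefficient of $y^n$. We call $\alpha$ \textit{normal in $\FF_p((y))$} if, for all $m\geq1$ and $\mathbf a\in\FF_p^m$,
\[
\lim_{N\to\infty}\frac1N\#\bigl\{0\leq n<N\ :\ (\alpha[n],\dots,\alpha[n+m-1])=\mathbf a\bigr\}=p^{-m}.
\]
The \textit{complexity} of a Laurent series counts the distinct blocks of $m$ consecutive digits in it, as a function of $m$. The series has \textit{zero entropy} if this function grows subexponentially.

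Earlier work on digits in this setting has mostly found regularity. Algebraic series have at most linear complexity, by theorems of Christol \cite{Chr79} and Cobham \cite{Cob72}, and so they are never normal. Allouche \cite{All90} and Berth\'e \cite{Ber93} used explicit digit patterns to prove the transcendence of $\tilde\pi$ and of certain quotients $\zeta(n)/\tilde\pi^n$. Beals and Thakur \cite{BT98} studied the computational complexity of such constants. Firicel \cite{Fir11} raised the analogue of question (1), asking how complex the expansions of Carlitz's constants are. She proved that the complexity of $1/\Pi_q$ is linear for $q\geq3$ and quadratic for $q=2$. To our knowledge, none of these constants has been shown to be normal, or even to have positive entropy.

Our first result, proved in \S6.3, settles the question for all reciprocal zeta values when $q=2$.

\begin{theorem}\label{T:A}
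Let $q=2$ and $n\geq1$. Then $1/\zeta(n)$ is normal in $K_\infty=\FF_2((1/\theta))$ if and only if $n$ is odd and $n\geq3$. The same holds for $\tilde\pi^{-n}$.
\end{theorem}

Firicel also showed that the class $\mathcal P$ of series of at most polynomial complexity and the class $\mathcal Z$ of series of zero entropy are $K$-vector spaces, and she left their behavior under products open.

\begin{corollary}\label{C:A}
For every $q$, the $(q^2-1)$-st power of the series $1/\Pi_q\in\mathcal P$ has positive entropy. Hence neither $\mathcal P$ nor $\mathcal Z$ is closed under multiplication.
\end{corollary}

\begin{remark}
For real numbers, Bergelson and Downarowicz \cite{BD25} constructed examples in which multiplication by a deterministic number raises the entropy from zero to its maximum. Their notion of entropy is measure-theoretic, and their numbers are designed for that purpose.
\end{remark}

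\subsection{Gamma values and values at CM points}
When $q-1$ divides $n$, the value $\zeta(n)$ lies in the subfield $\FF_p((\theta^{1-q}))$ of $K_\infty$. For $q>2$ this subfield is proper, so normality has to be understood there.

We consider two more special functions (see \cite{Gos96,Tha04} and \cite{Gek88}). They are the \textit{geometric gamma function} and, for $k>0$ divisible by $q-1$, the \textit{Eisenstein series} of weight $k$, normalized to have the value $1$ at the cusp:
\[
\Gamma(z):=\frac1z\prod_{a\in A_+}\Bigl(1+\frac za\Bigr)^{-1},\qquad
\mathcal E_k(z):=-\frac{1}{\zeta(k)}\sum_{(a,a')\in A^2\setminus\{0\}}\frac{1}{(az+a')^k}.
\]
The latter is a Drinfeld modular form for $\GL_2(A)$, and we evaluate it at a CM point $z_0\in\FF_{q^2}\setminus\FF_q$.

\begin{theorem}\label{T:B}
Let $q$ be arbitrary and let $d\geq2$.
\begin{itemize}
\item[(i)] The series $1/\zeta(q^d-1)$ and $\tilde\pi^{1-q^d}$ are normal in $\FF_p((\theta^{1-q}))$.
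\item[(ii)] The series $\Gamma(1/\theta)^{1-q^d}$ is normal in $\FF_p((1/\theta))$, which is $K_\infty$ when $q=p$.
\item[(iii)] For $k=q^{2d}-1$, the series $\mathcal E_k(z_0)$ is normal in $\FF_p((\theta^{1-q}))$.
\end{itemize}
\end{theorem}

\begin{remark}
Our method applies only to negative powers of $\tilde\pi$. Questions (1) and (2) remain open for $\tilde\pi^{q-1}$ and for the values $\zeta(n)$ themselves. For $q>2$ we do not determine all $n$ for which $1/\zeta(n)$ is normal.
\end{remark}

\subsection{A family of infinite products}\label{SS:family}
The results above follow from a single statement. Let $r>1$ be a power of $p$ and let $b$ be a positive divisor of $r-1$. Define
\[
N_0:=1,\qquad N_{i+1}:=rN_i+b,\qquad \Xi:=\prod_{i\geq0}\bigl(1-y^{N_i}\bigr)\in\FF_p[[y]].
\]
Let $E$ be a set of $d\geq2$ non-negative integers with $0\in E$, and put $s:=(r-1)\sum_{l\in E}r^l$.

\begin{theorem}\label{T:C}
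Assume that $r=2$ or that $E=\{0,1,\dots,d-1\}$. Then $\Xi^s$ is normal in $\FF_p((y))$.
\end{theorem}

\begin{remark}
As in the work of Anderson and Thakur \cite{AT90}, we separate a variable moved by the Frobenius map from a variable $T$ which is kept fixed. Cartier operators then describe the blocks of digits of $\Xi^s$ by products of matrices over $\FF_p[T,T^{-1}]$, in the manner of regular sequences \cite{AS92}. Normality becomes the equidistribution of a random walk on a compact group.

For automorphisms of real tori, such equidistribution is due to Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM11}; see also Benoist and Quint \cite{BQ11}. Those theorems do not apply here, since the characteristic is positive and our matrices act non-invertibly. We first prove that the limit distributions have positive entropy, by a repulsion argument in the spirit of \cite{EM04} and \cite{BFLM11}. We then adapt the method of Host \cite{Hos95}. To make his estimate uniform, we compare the end points of two independent words, a device which resembles the exponential drift of \cite{BQ11}.
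\end{remark}

\subsection{Outline of the paper}
In \S2 we collect facts on normal series, two-sided sequences and random matrices. In \S3 we study the transition matrices, and in \S4 we relate them to the digits of $\Xi^s$. In \S5 we prove that the limit distributions of the digits have positive entropy. In \S6 we show that they are uniform and deduce the results stated above. The assumption in Theorem \ref{T:C} is used only in Proposition \ref{P:content}, which is proved in Appendix A.

\section{Preliminaries and Background}
This section fixes notation and states the standard results that we need. We set $R:=\FF_p[T,T^{-1}]$ and $F:=\FF_p(T)$. The places of $F$ are $0$, $\infty$ and the primes $\mathfrak p$ of $R$, normalized by $|T|_0=p^{-1}$, $|T|_\infty=p$ and $|\mathfrak p|_{\mathfrak p}=p^{-\deg\mathfrak p}$. The completion at $\mathfrak v$ is $F_{\mathfrak v}$, and $\cO:=\FF_p[[T]]\subset F_0$. Vectors and matrices carry the maximum norm, and $\log$ is taken to the base $p$.

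\subsection{Normal Laurent series}
Put $\psi(a):=e^{2\pi ia/p}$ for $a\in\FF_p$. Call $\alpha\in\FF_p((y))$ \textit{balanced} if $\sum_{0\leq n<N}\psi(\alpha[n])=o(N)$. By Fourier inversion on $\FF_p^m$, a series $\alpha$ is normal if and only if $f\alpha$ is balanced for every non-zero $f\in\FF_p[y,y^{-1}]$.

\begin{lemma}[{cf.~Wall \cite{Wal49}}]\label{L:Wall}
If $\alpha(y)$ is normal, then so are $\varphi\alpha$ for $\varphi\in\FF_p(y)^\times$ and $\alpha(-y)$.
\end{lemma}

\begin{proof}
Let $\beta:=\varphi\alpha$ and choose $h_0\geq1$ such that $(y^{-h_0}-1)\varphi$ is a Laurent polynomial. For every positive multiple $h$ of $h_0$, the series $(y^{-h}-1)\beta$ is balanced, and its digits are $\beta[n+h]-\beta[n]$. By van der Corput's inequality, both $\psi(\beta[n])$ and $(-1)^n\psi(\beta[n])$ have mean zero. Thus $\psi(\beta[n])$ has mean zero on the even and on the odd integers, so $\beta(y)$ and $\beta(-y)$ are balanced. Since $\varphi$ is arbitrary, the lemma follows.
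\end{proof}

\subsection{Two-sided sequences}
Let $\be_0,\dots,\be_{d-1}$ be the standard basis of the space of columns $R^d$, and consider the compact group $\cX:=\Hom_{\FF_p}(R^d,\FF_p)$. We identify $x\in\cX$ with the two-sided series $\sum_{i\in\ZZ}x_iT^{-i}$ whose coefficients are the rows $x_i:=(x(T^i\be_j))_j\in\FF_p^d$. For $M\in\Mat_d(R)$, the product $xM$ is the map $v\mapsto x(Mv)$. In particular $x\mapsto xT$ is the shift. The words \textit{invariant}, \textit{ergodic} and \textit{entropy}, applied to probability measures on $\cX$, refer to the shift. We write $\widehat\nu(v):=\int\psi(x(v))\,d\nu(x)$.

The \textit{height} $\hgt$ of an element, vector or matrix over $R$ is the least $h\geq0$ such that all exponents of $T$ occurring in it lie in $[-h,h]$. Intervals are intervals of integers.

\begin{definition}
An element $\omega\in\cX$ has \textit{order at most $D$} if $\omega g=0$ for some non-zero $g\in\FF_p[T]$ of degree at most $D$. We call $x\in\cX$ \textit{$D$-recurrent on an interval $I$} if it agrees on $I$ with an element of order at most $D$.
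\end{definition}

\begin{remark}\label{R:rec}
We will use the following elementary facts.
\begin{itemize}
\item[(i)] Two elements of order at most $D$ which agree on more than $2D$ consecutive integers are equal.
\item[(ii)] Let $M\in\Mat_d(R)$ be non-singular of height at most $h$. If $xM$ vanishes on $I$, then $x$ is $2dh$-recurrent on the interval obtained by removing $2dh$ points from each end of $I$. Indeed, multiplying by the adjugate of $M$ shows that $x$ satisfies there the linear recurrence given by $\det M$, and a finite solution extends in both directions.
\item[(iii)] Sending a rational function to the difference of its expansions at $\infty$ and at $0$ identifies $(F/R)^d$ with the elements of finite order, compatibly with the action of matrices. If $\omega$ is represented by the row $z\in F^d$, then its order is $\sum_{\mathfrak p}\max(0,\log\dnorm{z}_{\mathfrak p})$.
\end{itemize}
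\end{remark}

\subsection{Products of random matrices}
Let $M_0,\dots,M_{r-1}\in\GL_d(F_{\mathfrak v})$. For a word $w=a_1\cdots a_m$ in the letters $0,\dots,r-1$, put $M_w:=M_{a_1}\cdots M_{a_m}$. Unless stated otherwise, $\PP$ and $\EE$ refer to a uniformly random word $w$ of length $m$.

The family is \textit{strongly irreducible} if it permutes no finite non-empty set of non-zero proper subspaces. In that case, for $v\neq0$, no finite union of proper subspaces contains all the vectors $M_wv$. The \textit{Lyapunov exponent} of the family is $\lambda_{\mathfrak v}:=\lim_m\frac1m\EE\log\dnorm{M_w}$.

\begin{theorem}[{see \cite[Chap.~4]{BQ16}}]\label{T:RM}
Assume that the family is strongly irreducible.
\begin{itemize}
\item[(i)] For each $\eta>0$ there are $C,c>0$ such that, for all $m$ and all $v\neq0$,
\[
\PP\bigl(\log\dnorm{M_wv}\leq\log\dnorm{v}+(\lambda_{\mathfrak v}-\eta)m\bigr)\leq Ce^{-cm}.
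\]
\item[(ii)] For each $v\neq0$, we have $\sup_m\PP(\dnorm{M_wv}\leq\epsilon\dnorm{M_w})\to0$ as $\epsilon\to0$.
\item[(iii)] Suppose that $M_0$ has a simple eigenvalue of larger absolute value than all the others. Then, for each $v\neq0$, the law of the line through $M_wv$ converges to a measure which gives mass zero to every hyperplane.
\end{itemize}
\end{theorem}

Part (ii) is \cite[Prop.~4.21]{BQ16}, and (iii) follows from it and \cite[Prop.~4.7]{BQ16}. By \cite[Thm.~4.28]{BQ16}, $\frac1m\EE\log(\dnorm{M_wv}/\dnorm v)$ tends to $\lambda_{\mathfrak v}$ uniformly in $v$. Cutting $w$ into pieces of a fixed large length and applying the Azuma--Hoeffding inequality gives (i). Strong irreducibility passes to transposes and to inverses, so the theorem also applies to rows and to the matrices $M_w^{-1}$.

\section{Transition matrices}
From now on $r,b,E,d,s$ are as in Theorem \ref{T:C}. The goal of this section is to introduce the matrices which govern the digits of $\Xi^s$ and to describe their products at each place of $F$.

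\subsection{Basic properties of transition matrices}
Define powers of $T$ by $\xi_0:=1$ and $\xi_{l+1}:=T\xi_l^r$. They are pairwise distinct. Put
\[
Q(X):=\prod_{l\in E}(1-\xi_lX),\qquad P(X):=Q(X)^{r-1}=\sum_nc_nX^n,
\]
where $c_n=0$ for $n<0$. For $0\leq a<r$, the \textit{transition matrix} $M_a$ is
\[
M_a:=\bigl(c_{a-i+rj}\,T^j\bigr)_{0\leq i,j<d}\in\Mat_d(\FF_p[T]).
\]

\begin{example}
The matrices for $1/\zeta(3)$ over $\FF_2[\theta]$ come from $r=2$ and $E=\{0,1\}$. They are
\[
M_0=\begin{pmatrix}1&T^2\\0&T+T^2\end{pmatrix},\qquad M_1=\begin{pmatrix}1+T&0\\1&T^2\end{pmatrix}.
\]
\end{example}

Identify a row $(z_i)$ with the polynomial $z=\sum z_iX^i$ of degree less than $d$. Then $zM_a=\cC_a(Pz)$, where $\cC_a(\sum\varphi_nX^n):=\sum_j\varphi_{a+rj}(TX)^j$. For a polynomial $h=\sum h_jX^j$, set $h^*:=\sum h_j^r(TX)^j$. The map $h\mapsto h^*$ is multiplicative, and
\begin{equation}\label{E:cartier}
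\cC_a(h^r\varphi)=h^*\,\cC_a(\varphi),\qquad \cC_a\Bigl(\frac1{1-\xi X}\Bigr)=\frac{\xi^a}{1-T\xi^rX}.
\end{equation}
The polynomials $Q_l:=Q/(1-\xi_lX)$, $l\in E$, form a basis of the space of rows over $F$. Since $PQ_l=Q^r/(1-\xi_lX)$, we get
\begin{equation}\label{E:basis}
Q_lM_a=\xi_l^aQ_l^*=\xi_l^a\prod_{j\in E\setminus\{l\}}(1-\xi_{j+1}X).
\end{equation}
Let $\Delta:=\prod(\xi_j-\xi_l)$, the product being over $j<l$ in $E$. Let $S$ be the set of primes of $R$ dividing $\Delta$. It contains $T-1$.

\begin{lemma}\label{L:basic}
The following statements hold.
\begin{itemize}
\item[(i)] Up to sign, $\det M_a$ is the product of $\Delta^{r-1}$ and a power of $T$.
\item[(ii)] The family $(M_a)$ is strongly irreducible over every extension of $F$.
\item[(iii)] At the place $0$, the matrix $M_0$ has simple eigenvalues $1$ and $\kappa\in F_0$ with $|\kappa|_0=|T|_0$. Its other eigenvalues are smaller than $\kappa$ in absolute value.
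\end{itemize}
\end{lemma}

\begin{proof}
(i) The determinant of the rows $Q_l$ is $\pm\Delta$, and that of the rows $Q_l^*$ is $\pm T^{d(d-1)/2}\Delta^r$. Now use \eqref{E:basis}.

(ii) Let $\mathcal W$ be a finite non-empty set of non-zero spaces of rows permuted by the $M_a$. By \eqref{E:basis}, $Q_lM_1M_0^{-1}=\xi_lQ_l$. Some positive power of $M_1M_0^{-1}$ fixes every $W\in\mathcal W$, and it has distinct eigenvalues. Hence every $W$ is spanned by some of the $Q_l$. Thus $Q_j\in W$ as soon as some element of $W$ is non-zero at $X=1/\xi_j$. By \eqref{E:basis}, $Q_lM_0$ is non-zero at $1/\xi_j$ unless $j-1\in E\setminus\{l\}$.

Taking $j=0$, we see that $Q_0\in WM_0$ for all $W$. So the intersection $W_0$ of the members of $\mathcal W$ contains $Q_0$. It is stable under $M_0$ and spanned by some of the $Q_l$. Induction on $j\in E$ now gives $Q_j\in W_0$: take $l=j-1$ if $j-1\in E$, and $l=0$ otherwise. Therefore no member of $\mathcal W$ is proper.

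(iii) Column $0$ of $M_0$ is $\be_0$, and column $j$ is divisible by $T^j$. So the eigenvalues of $M_0$ are $1$ and those of the block $TM'$ formed by the indices $i,j\geq1$. Modulo $T$, only the column $j=1$ of $M'$ can be non-zero. Its diagonal entry is $c_{r-1}\equiv1$, because $P\equiv(1-X)^{r-1}$. Hence the characteristic polynomial of $M'$ reduces to $Z^{d-2}(Z-1)$, and Hensel's lemma applies.
\end{proof}

The proof of the next proposition is given in Appendix A.

\begin{proposition}\label{P:content}
For every word $w$ and every prime $\mathfrak p$ of $R$, we have $M_w\not\equiv0\pmod{\mathfrak p}$.
\end{proposition}

\begin{corollary}\label{C:growth}
We have $\lambda_{\mathfrak p}=0$ for every prime $\mathfrak p$, and $\lambda:=\lambda_0+\lambda_\infty>0$. Moreover, there are $C,c>0$ such that
\begin{equation}\label{E:atoms}
\PP(zM_w=z')\leq Ce^{-cm}
\end{equation}
for all $m$ and all non-zero rows $z,z'\in F^d$.
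\end{corollary}

\begin{proof}
Proposition \ref{P:content} says that $\dnorm{M_w}_{\mathfrak p}=1$. At every place, $\dnorm M^d\geq|\det M|$. Since $\det M_a$ is not a monomial, $|\det M_a|_0|\det M_a|_\infty\geq p$, and so $\lambda\geq1/d$.

Now work at the prime $T-1$. There $|\det M_a^{-1}|\geq p$, so the Lyapunov exponent of the inverses is at least $1/d$. If $zM_w=z'$, then
\[
\log\frac{\dnorm{zM_w}}{\dnorm z}+\log\frac{\dnorm{z'M_w^{-1}}}{\dnorm{z'}}=0.
\]
Hence one of the two events of Theorem \ref{T:RM}(i), with $\eta=1/(3d)$, occurs.
\end{proof}

\subsection{Scalars at the place $0$}
Let $\Sph:=(F_0^d\setminus\{0\})/T^{\ZZ}$, which we identify with the compact set of columns of norm one. Both $\GL_d(F_0)$ and $\cO^\times$ act on $\Sph$. The equicontinuity argument below is standard for compact extensions of projective spaces (cf.~\cite{GR07,BQ14}).

\begin{proposition}\label{P:scalars}
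There is an open subgroup $U\subseteq\cO^\times$ such that, for every $v\in\Sph$, each limit point of the laws of $M_wv\in\Sph$ as $m\to\infty$ is invariant under $U$.
\end{proposition}

\begin{proof}
By Lemma \ref{L:basic}(iii), there are non-zero columns $u_1,u_2$ and rows $\ell_1,\ell_2$ over $F_0$ with $M_0^j=u_1\ell_1+\kappa^ju_2\ell_2+o(|\kappa|_0^j)$. Put $\rho(w):=\ell_1M_wu_1$. Let $\mathcal G$ be the closed subgroup of $F_0^\times$ generated by $T$ and the non-zero values of $\rho$.

By strong irreducibility, there are words $w,w'$ for which $\rho(w)$, $\ell_1M_wu_2$, $\rho(w')$ and $\ell_2M_{w'}u_1$ are all non-zero. Then, for some $\gamma\neq0$,
\[
\frac{\rho(w0^jw')}{\rho(w)\rho(w')}=1+\gamma\kappa^j(1+o(1))\qquad(j\to\infty).
\]
So for every large $i$, the group $\mathcal G$ has an element $t$ with $|t-1|_0=p^{-i}$. As $\mathcal G$ is closed and the residue field is $\FF_p$, the group $U:=\mathcal G\cap\cO^\times$ is open.

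Let $\chi$ be a continuous character of $F_0^\times/T^{\ZZ}$, and let $\phi$ be a continuous function on $\Sph$ with $\phi(tu)=\chi(t)\phi(u)$. Such functions span a dense subspace of $C(\Sph)$. Put $\mathcal M\phi(u):=\frac1r\sum_a\phi(M_au)$. The supremum norms of the functions $\mathcal M^m\phi$ decrease to a limit $\Theta$. It suffices to show that $\chi$ is trivial on $\mathcal G$ if $\Theta>0$.

If $\dnorm{M_wu}\geq\epsilon\dnorm{M_w}$, then $\dnorm{M_wu'-M_wu}\leq\epsilon^{-1}\dnorm{u'-u}\dnorm{M_wu}$. By Theorem \ref{T:RM}(ii), the functions $\mathcal M^m\phi$ are therefore equicontinuous. Let $\phi_\infty$ be the uniform limit of a subsequence. Then $\mathcal M^j\phi_\infty$ has norm $\Theta$ for all $j\geq0$. Choose $v_j\in\Sph$ at which this norm is attained. The number $\phi_\infty(M_wv_j)$ must then be the same for all $w$ of length $j$, and it has absolute value $\Theta$.

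Let $v_j\to v_\infty$ along a subsequence, and choose a word $w_0$ with $u':=u_1\ell_1M_{w_0}v_\infty\neq0$. Given a word $w$ of length $n$ with $\rho(w)\neq0$, compare the words $0^iw0^{i'}w_0$ and $0^{i+n+i'}w_0$ of length $j$, where $i,i'\to\infty$. In the limit we obtain $\phi_\infty(\rho(w)u')=\phi_\infty(u')\neq0$. Thus $\chi(\rho(w))=1$.
\end{proof}

\section{Blocks of digits}
Our goal in this section is to express the digits of $\Xi^s$ through the transition matrices and to exclude very long linear recurrences among them. Fix a non-zero $f\in\FF_p[y,y^{-1}]$ and put $\alpha:=f\,\Xi^s$. To prove Theorem \ref{T:C}, we must show that $\alpha$ is balanced. The letters $C,c$ denote positive constants which may change from line to line. They, and all implied constants, may depend on $r,b,E$ and $f$.

\subsection{Self-similarity}
We embed $R$ in $\FF_p[y,y^{-1}]$ by $T=y^{-b}$, and we put $X_i:=y^{N_i}$. Then $X_i^r=TX_{i+1}$, and hence $X_i^{r^l}=\xi_lX_{i+l}$. It follows that $\Xi^{r^l}=\prod_{i\geq l}(1-\xi_lX_i)$. So, with $k_*:=\max E$, there is a non-zero Laurent polynomial $f_*$ such that
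\[
\alpha=\lim_{k\to\infty}B_k,\qquad B_k:=f_*\prod_{k_*\leq i<k}P(X_i)\quad(k\geq k_*).
\]
Each factor $P(X_i)$ is a polynomial in $y$ with constant term $1$ and degree at most $(r-1)dN_i$, and $(r-1)\sum_{i<k}N_i\leq N_k$. Therefore
\begin{equation}\label{E:support}
B_k[n]=0\ \text{ for }n\notin[-C,dN_k+C],\qquad B_k[n]=\alpha[n]\ \text{ for }n\leq N_k-C.
\end{equation}
Define an $R$-linear map $G_k:R^d\to\FF_p[y,y^{-1}]$ by
\[
G_k(v):=B_k\sum_{j=0}^{d-1}v_jX_k^{-j}.
\]
In particular $G_k(\be_0)=B_k$.

Given $k$ and a word $w=a_1\cdots a_m$, put $n_w:=\sum_ia_iN_{k+i-1}$. We call the intervals $[n_w,n_w+N_k)$ the \textit{blocks of level $k$}. By induction on $m$, they are disjoint and lie in $[0,N_{k+m})$. They miss at most $br^m$ points of that interval, and at most $bm$ consecutive ones.

\begin{lemma}\label{L:block}
If $w$ has length $m$ and $\min(n,N_k-n)\geq C(m+\hgt(v))$, then
\[
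G_{k+m}(v)[n_w+n]=G_k(M_wv)[n].
\]
\end{lemma}

\begin{proof}
For a letter $a$, we have
\[
X_k^{-a}G_{k+1}(v)=B_kP(X_k)\sum_jv_jT^jX_k^{-a-rj}
=\sum_{i\in\ZZ}B_kX_k^{-i}\sum_jc_{a-i+rj}T^jv_j.
\]
The terms with $0\leq i<d$ add up to $G_k(M_av)$. By \eqref{E:support}, the terms with $i<0$ only involve exponents at least $N_k-C(1+\hgt(v))$, and those with $i\geq d$ only involve exponents at most $C(1+\hgt(v))$. This proves the case $m=1$. The general case follows by removing the letters of $w$ from the right, since each matrix raises the height by $O(1)$.
\end{proof}

\begin{definition}
Define $x^{k,n}\in\cX$ by $x^{k,n}(v):=G_k(v)[n]$. Let $\nu_k$ be the law of $x^{k,n}$ when $n$ is uniform in $[0,N_k)$. Let $\cN$ be the set of weak limit points of the sequence $(\nu_k)$.
\end{definition}

Since $x^{k,n}T=x^{k,n+b}$, shifting a set by $j$ changes its $\nu_k$-measure by at most $b|j|/N_k$. In particular, the measures in $\cN$ are invariant. By Lemma \ref{L:block}, if $\cA\subseteq\cX$ depends only on the coordinates in $[-L,L]$, then
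\begin{equation}\label{E:step}
\bigl|\nu_{k+m}(\cA)-\EE\,\nu_k\{x:xM_w\in\cA\}\bigr|\leq C(m+L)/N_k.
\end{equation}
Passing to subsequences, we obtain the following.

\begin{corollary}\label{C:back}
For all $\nu\in\cN$ and $m\geq1$, there is $\nu^{(m)}\in\cN$ such that $\nu$ is the law of $xM_w$, where $x$ has law $\nu^{(m)}$ and $w$ is an independent random word of length $m$.
\end{corollary}

\subsection{Rational approximations}
We first bound the irrationality exponent of $\alpha$, by the usual argument with Pad\'e approximants.

\begin{lemma}\label{L:irr}
There is $C_0$ such that, for all large $h$, no non-zero $g\in\FF_p[y,y^{-1}]$ with exponents in $[-h,h]$ satisfies $(g\alpha)[n]=0$ for all $h\leq n\leq C_0h$.
\end{lemma}

\begin{proof}
Let $\Phi(X):=\prod_{i\geq0}P(X^{r^i}/\xi_i)\in R[[X]]$, so that $\alpha=B_k\Phi(X_k)$. At the place $\infty$, this product converges for $|X|<|T|^{1/(r-1)}$. It has infinitely many zeros in that disc, namely the points $\xi_i^{1/r^i}$. So $\Phi$ is not a rational function. By linear algebra, there are $V,W\in R[X]$ of degree at most $d$, with $V\neq0$, such that $V\Phi-W$ has a zero of finite order $e\geq2d+1$ at $X=0$. For large $k$, the series
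\[
\epsilon_k:=V(X_k)\alpha-B_kW(X_k)
\]
then has $y$-adic valuation $eN_k+O(1)$.

Put $C_0:=3re+2$ and suppose that $g$ exists. Write $g\alpha=g'+\epsilon$, where $g'$ is a Laurent polynomial of degree less than $h$ and $\epsilon$ has valuation greater than $C_0h$. Take $k$ minimal with $N_k\geq3h$, so that $N_k\leq3rh+b$. We have
\[
g\epsilon_k-V(X_k)\epsilon=V(X_k)g'-gB_kW(X_k).
\]
On the left, the first term has smaller valuation than the second. So the left side is non-zero, of valuation at least $eN_k-h-O(1)\geq2dN_k+2h-O(1)$. By \eqref{E:support}, the right side is a Laurent polynomial of degree at most $2dN_k+h+O(1)$. This is impossible for large $h$.
\end{proof}

Set $\beta_k(L,D):=\nu_k\{x: x\text{ is $D$-recurrent on }[0,L)\}$.

\begin{proposition}\label{P:top}
There is $C_1$ such that $\beta_k(L,D)\leq bL/N_k$ whenever $k$ is large and $L\geq C_1(D+k)$.
\end{proposition}

\begin{proof}
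Suppose that $0\leq n\leq N_k-bL$ and that $x^{k,n}$ is $D$-recurrent on $[0,L)$. It is enough to reach a contradiction. There is a non-zero $g\in\FF_p[T]$ of degree at most $D$ such that $G_k(g\be_j)[n']=0$ for all $j$ and all $n'\equiv n\pmod b$ in the interval $J:=[n,n+b(L-D))$.

Take $k'$ maximal with $N_{k'+b}\leq L/4$, and put $m:=k-k'$. Then $N_{k'}\geq cL$. If $C_1$ is large, $J$ contains a block of level $k'+b$. Since all $N_i\equiv1\pmod b$, the blocks of level $k'$ inside it have starting points $n_w$ in every class modulo $b$.

For each of these words $w$, Lemma \ref{L:block} gives $G_{k'}(gM_w\be_j)[n']=0$ for all $j$ and all $n'\equiv n-n_w\pmod b$ with
\begin{equation}\label{E:range}
C(D+k)\leq n'\leq N_{k'}-C(D+k).
\end{equation}
By Lemma \ref{L:basic}(i) and Cramer's rule, $\Delta^{(r-1)m}\be_0$ is a combination of the columns $M_w\be_j$ with coefficients in $R$ of height $O(k)$. Multiplication by $T$ preserves the classes of exponents modulo $b$. Letting $w$ vary and using \eqref{E:support}, we find that
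\[
\bigl(g\Delta^{(r-1)m}\alpha\bigr)[n']=0
\]
for every $n'$ in the range \eqref{E:range}, with a larger $C$. The constants $C,c$ do not depend on $C_1$. For large $C_1$, this contradicts Lemma \ref{L:irr}.
\end{proof}

\section{Entropy of limit measures}
In this section we prove that the measures in $\cN$ give exponentially small mass to long blocks. The main point is that a stretch on which $x$ is recurrent tends to shrink under multiplication by $M_w$. A recurrent stretch at one level therefore comes from a longer one at a lower level, until Proposition \ref{P:top} applies.

\subsection{Linear recurrences}

\begin{lemma}\label{L:shrink}
There is $C_2$ with the following property. Let $\eta>0$ and $L\geq C_2(D+m)$. Suppose that $x\in\cX$ is not $(D+|S|\eta m)$-recurrent on
\[
I':=\bigl[-(\lambda_0-\eta)m,\ L+(\lambda_\infty-\eta)m\bigr).
\]
Then $\PP\bigl(xM_w\text{ is $D$-recurrent on }[0,L)\bigr)\leq Ce^{-cm}$, where $C,c$ may also depend on $\eta$.
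\end{lemma}

\begin{proof}
Let $\mathcal W$ be the set of words in question, which we may assume to be non-empty. For $w\in\mathcal W$, let $\omega_w$ have order at most $D$ and agree with $xM_w$ on $[0,L)$. Let $g_w$ be a non-zero polynomial of degree at most $D$ which kills $\omega_w$. Let $I_0$ be the middle half of $[0,L)$, and take $C_2$ large.

Remark \ref{R:rec}(ii), applied to $g_wM_w$, shows that $x$ agrees on $I_0$ with an element $\omega$ of order $O(D+m)$. By Remark \ref{R:rec}(i), $\omega$ does not depend on $w\in\mathcal W$, and $\omega M_w=\omega_w$. Represent $\omega$ by a row $z\in F^d$. Write $x-\omega=z^-+z^+$, where $z^-$ is supported to the left of $I_0$ and $z^+$ to the right. Then $z^-\in F_0^d$ and $z^+\in F_\infty^d$. The largest point of the support of $z^-$ is $\log\dnorm{z^-}_0$, and the smallest point of the support of $z^+$ is $-\log\dnorm{z^+}_\infty$. We use the convention $\log0=-\infty$.

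For $w\in\mathcal W$, the sum $z^-M_w+z^+M_w$ vanishes on $[0,L)$, and its two terms are supported on opposite sides of $L/2$. Hence
\[
\log\dnorm{z^-M_w}_0<0,\qquad\log\dnorm{z^+M_w}_\infty\leq-L.
\]
The rows $z^-$, $z^+$ and $z$ do not depend on $w$. Apply Theorem \ref{T:RM}(i) to those which are non-zero, at the places $0$, $\infty$ and $\mathfrak p\in S$ respectively. This gives an exceptional set of words of probability at most $Ce^{-cm}$.

Suppose that some $w\in\mathcal W$ is not exceptional. Then $\log\dnorm{z^-}_0<-(\lambda_0-\eta)m$ and $\log\dnorm{z^+}_\infty\leq-L-(\lambda_\infty-\eta)m$, so $x=\omega$ on $I'$. For $\mathfrak p\in S$, we have $\log\dnorm z_{\mathfrak p}\leq\log\dnorm{zM_w}_{\mathfrak p}+\eta m$, because $\lambda_{\mathfrak p}=0$. At the other primes, $M_w$ is an isometry. By Remark \ref{R:rec}(iii), $\omega$ has order at most $D+|S|\eta m$. This contradicts the assumption on $x$.
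\end{proof}

\begin{proposition}\label{P:dioph}
There is $\delta>0$ such that, for all $\nu\in\cN$ and $L\geq1$,
\[
\nu\{x:x\text{ is $\delta L$-recurrent on }[0,L)\}\leq Ce^{-cL}.
\]
\end{proposition}

\begin{proof}
Fix $\delta:=\min(1/(4C_1),1/(2C_2))$, and fix $0<\eta\leq\lambda/4$ with $|S|\eta\leq\delta\lambda/3$. Write $\beta_k(L):=\beta_k(L,\delta L)$. We may assume that $L$ is large. Put $m:=\lfloor\delta L\rfloor$ and $L':=L+\lceil\lambda m/3\rceil$. The interval $I'$ of Lemma \ref{L:shrink} has at least $L'$ points, and $\delta L+|S|\eta m\leq\delta L'$. Combining that lemma with \eqref{E:step}, and shifting $I'$ by $O(m)$, we get
\begin{equation}\label{E:iterate}
\beta_k(L)\leq\beta_{k-m}(L')+Ce^{-cL}+CL/N_{k-m}.
\end{equation}

Now let $k$ be large in terms of $L$, and set $(k_0,L_0):=(k,L)$. As long as $L_i<2C_1k_i$, put
\[
m_i:=\lfloor\delta L_i\rfloor,\qquad k_{i+1}:=k_i-m_i,\qquad L_{i+1}:=L_i+\lceil\lambda m_i/3\rceil.
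\]
Whenever a step is made, we have $m_i\leq k_i/2$ and $\lambda(k-k_i)/3\leq L_i<2C_1k_i$. So all the $k_i$ are at least $ck$, all the $L_i$ are at most $Ck$, and there are at most $k$ steps. The last pair satisfies $L_i\geq C_1(\delta L_i+k_i)$, so Proposition \ref{P:top} applies to it. Adding the inequalities \eqref{E:iterate} gives
\[
\beta_k(L)\leq C\sum_ie^{-cL_i}+Ck^2r^{-ck}.
\]
The $L_i$ increase strictly, so the sum is $O(e^{-cL})$. Letting $k\to\infty$ finishes the proof.
\end{proof}

\subsection{Positivity of the entropy}

\begin{theorem}\label{T:entropy}
Almost every ergodic component of a measure $\nu\in\cN$ has positive entropy.
\end{theorem}

\begin{proof}
Let $L:=C_3m$ for a large integer $C_3$, and fix a pattern on $I:=[-L,2L)$. Suppose that $x$ is not $\delta L$-recurrent on $[0,L)$. Let $\mathcal W$ be the set of words of length $m$ for which $xM_w$ shows the given pattern on $I$.

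We claim that the columns of the matrices $M_w-M_{w'}$, for $w,w'\in\mathcal W$, do not span $F^d$. Otherwise $d$ of them form a non-singular matrix $M$ of height $O(m)$ such that $xM$ vanishes on $I$. For large $C_3$, this contradicts the assumption on $x$, by Remark \ref{R:rec}(ii).

Hence there is a non-zero row $z\in F^d$ such that $zM_w$ is constant on $\mathcal W$. By \eqref{E:atoms}, $\PP(\mathcal W)\leq Ce^{-cm}$. Now use Corollary \ref{C:back}, and apply Proposition \ref{P:dioph} to $\nu^{(m)}$. It follows that every pattern on $I$ has $\nu$-measure at most $Ce^{-cm}$.

By the Shannon--McMillan--Breiman theorem, for $\nu$-almost every $x$, the quantity
\[
-\frac1n\log\nu\{x':x'=x\text{ on }[0,n)\}
\]
converges to the entropy of the ergodic component of $x$. The bound above shows that this limit is positive.
\end{proof}

\section{Normality of special values}
We now prove that $\cN$ consists of the Haar measure alone, and we deduce the theorems of \S1. The letter $H$ denotes Shannon entropy, and $x_I$ denotes the restriction of $x$ to $I$.

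\subsection{Conditional Fourier coefficients}
For a compact open $\cO$-submodule $\cL\subset F_0^d$, let $\cF_\cL$ be the $\sigma$-algebra on $\cX$ generated by the maps $x\mapsto x(v)$ with $v\in R^d\cap\cL$. For $\cL=T^L\cO^d$, it is generated by the $x_i$ with $i\geq L$. Given an invariant measure $\tau$ and $u\in F_0^d$, choose $\tilde u\in R^d\cap(u+\cL)$ and set
\[
\Psi_\tau(u,\cL):=\int\bigl|\EE_\tau\bigl(\psi(x(\tilde u))\mid\cF_\cL\bigr)\bigr|^2\,d\tau.
\]
This does not depend on $\tilde u$, and $\Psi_\tau(Tu,T\cL)=\Psi_\tau(u,\cL)$. By Jensen's inequality,
\begin{equation}\label{E:jensen}
|\widehat\tau(u)|^2\leq\Psi_\tau(u,\cL)\qquad(u\in R^d).
\end{equation}

\begin{lemma}\label{L:equiv}
Let $M\in\Mat_d(R)$ be non-singular, and let $\sigma$ be the law of $xM$ when $x$ has the invariant law $\tau$. Then $\Psi_\tau(Mu,MT^L\cO^d)=\Psi_\sigma(u,T^L\cO^d)$ for all $u\in F_0^d$ and $L\in\ZZ$.
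\end{lemma}

\begin{proof}
We may take $u\in R^d$. Put $x':=xM$ and $\cF_L:=\cF_{MT^L\cO^d}$. Let $\cF_L'\subseteq\cF_L$ be generated by the $x_i'$ with $i\geq L$. The module $M\FF_p[T]^d$ has finite index in $R^d\cap M\cO^d$, since both are finitely generated of rank $d$ over $\FF_p[T]$. So $\cF_L$ is generated by $\cF_L'$ and a finite partition.

Moreover, $\cF_{L-1}$ is generated by $\cF_L$ and $x'_{L-1}$, and likewise for $\cF'_{L-1}$. By the chain rule and invariance, both $H(x'_{[L-n,L)}\mid\cF_L)$ and $H(x'_{[L-n,L)}\mid\cF'_L)$ are proportional to $n$. Their difference is bounded, so they are equal. Thus $x'_{[L-n,L)}$ has the same conditional law given $\cF_L$ as given $\cF_L'$. The same is then true of $x(Mu)=x'(u)$.
\end{proof}

\begin{proposition}[{cf.~Host \cite{Hos95}}]\label{P:Host}
Let $\sigma$ be ergodic with entropy $h(\sigma)>0$. Let $u\in\Sph$ have coordinates which are linearly independent over $F$. Then, for the Haar probability measure $dt$ on $\cO$,
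\[
\lim_{L\to\infty}\int_{\cO}\Psi_\sigma(tu,T^L\cO^d)\,dt=0.
\]
\end{proposition}

\begin{proof}
Let $\cF:=\cF_{\cO^d}$. For $i\geq1$, let $Y_i(x)$ be the value of $x$ on the polar part of $T^{-i}u$. Let $x,x'$ have law $\sigma$, agree on $[0,\infty)$, and be conditionally independent given those coordinates. Since $\Psi_\sigma(tu,T^L\cO^d)=\Psi_\sigma(T^{-L}tu,\cO^d)$, orthogonality of characters shows that the integral is the probability that $Y_i(x)=Y_i(x')$ for $1\leq i\leq L$. So we must prove that
\[
\cA:=\{Y_i(x)=Y_i(x')\text{ for all }i\geq1\}
\]
has probability zero.

We first claim that some $Y_i$ is not $\cF$-measurable modulo null sets. Assume the contrary. For large $L$, put $L':=\lfloor(L-1)/d\rfloor$. Solving $dL'$ linear equations in $L$ unknowns, we find $t\in\cO\setminus T^L\cO$ and $v_L\in\FF_p[T]^d$ of degree less than $L-L'$ with $v_L\equiv tu\pmod{T^L}$. Then $v_L\neq0$ and $\dnorm{v_L-tu}_0\leq p^{-L'}\dnorm{v_L}_0$. So the line through $v_L$ tends to the line through $u$. As $u$ lies in no hyperplane defined over $F$, every tail of the sequence $(v_L)$ spans $F^d$.

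For $0\leq i<L'$, the vector $T^{i-L}v_L$ is the polar part of $T^{i-L}tu$. Hence $Z:=(x(T^{i-L}v_L))_{0\leq i<L'}$ is a function of $Y_1,\dots,Y_L$. It is therefore both $\cF$-measurable and a function of $x_{[-L,0)}$. Write $h(v)$ for the entropy of the process $(x(T^iv))_{i\in\ZZ}$. Then
\[
L'h(v_L)\leq H(Z)\leq H(x_{[-L,0)})-H(x_{[-L,0)}\mid\cF)=H(x_{[-L,0)})-Lh(\sigma)=o(L).
\]
Thus $h(v_L)\to0$. If $d$ of the $v_L$ form a non-singular matrix $M$, the map $x\mapsto xM$ has finite kernel and so preserves entropy. Hence $h(\sigma)$ is at most the sum of their entropies. This forces $h(\sigma)=0$, and the claim follows.

By the claim, for some $L$ the function
\[
\vartheta:=1-\max_{\mathbf a\in\FF_p^L}\sigma\bigl((Y_1,\dots,Y_L)=\mathbf a\mid\cF\bigr)
\]
is positive on a set of positive measure. The difference $Y_{n+i}(x)-Y_i(xT^{-n})$ depends only on $x_{[-n,0)}$. So the conditional probability of $\cA$, given $x'$ and $x_{[-n,\infty)}$, is at most $1-\vartheta(xT^{-n})$. By martingale convergence, this conditional probability tends to $1$ almost surely on $\cA$. By ergodicity, $\limsup_n\vartheta(xT^{-n})>0$ almost surely. Hence $\cA$ has probability zero.
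\end{proof}

\subsection{Equidistribution}

\begin{theorem}\label{T:Haar}
The measures $\nu_k$ converge to the Haar measure of $\cX$.
\end{theorem}

\begin{proof}
Let $\nu\in\cN$ and $0\neq v\in R^d$. We show that $\widehat\nu(v)=0$. For each $m$, choose independently a random ergodic component $\tau$ of $\nu^{(m)}$ and two random words $w,w'$ of length $m$. Let $\sigma_m$ be the image of $\tau$ under $x\mapsto xM_{w'}$. It is a random ergodic measure with average $\nu$. So its law is the ergodic decomposition of $\nu$, and in particular does not depend on $m$.

Let $u_m\in\Sph$ be the class of $M_{w'}^{-1}M_wv$. For $u\in\Sph$, write $\Psi_L(\sigma,u):=\Psi_\sigma(u,T^L\cO^d)$. Corollary \ref{C:back}, \eqref{E:jensen} and Lemma \ref{L:equiv} with $M=M_{w'}$ give, for every $L$,
\begin{equation}\label{E:main}
|\widehat\nu(v)|^2=|\EE\,\widehat\tau(M_wv)|^2\leq\EE\,|\widehat\tau(M_wv)|^2\leq\EE\,\Psi_L(\sigma_m,u_m).
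\end{equation}

Let $g_m$ and $z_m$ be $M_{w'}^{-1}$ and $M_wv$, scaled by powers of $T$ to have norm one at the place $0$. Along a subsequence, $(\sigma_m,g_m,z_m)$ converges in law to a triple $(\sigma,g,z)$ in which $z$ is independent of $(\sigma,g)$. Let $\ell\in F^d$ be a non-zero row. By Theorem \ref{T:RM}(ii), $\ell g\neq0$ almost surely. By Theorem \ref{T:RM}(iii), Lemma \ref{L:basic}(iii) and independence, $\ell gz\neq0$ almost surely. Since $F$ is countable, the coordinates of $gz$ are almost surely linearly independent over $F$. In particular $gz\neq0$, and $(\sigma_m,u_m)$ converges in law to $(\sigma,u)$, where $u\in\Sph$ is the class of $gz$.

The function $\Psi_L(\sigma,u)$ is bounded, is Borel in $\sigma$, and depends only on $u$ modulo $T^L$. For each of these finitely many classes, we can approximate it by continuous functions of $\sigma$ in the $L^1$-norm of the common law of the $\sigma_m$. So we may pass to the limit in \eqref{E:main}. By Proposition \ref{P:scalars} and independence, $(\sigma,tu)$ has the same law as $(\sigma,u)$ for all $t\in U$. Therefore
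\[
|\widehat\nu(v)|^2\leq\EE\,\Psi_L(\sigma,u)\leq\frac1{\operatorname{vol}(U)}\,\EE\int_\cO\Psi_\sigma(tu,T^L\cO^d)\,dt.
\]
By Theorem \ref{T:entropy}, Proposition \ref{P:Host} and dominated convergence, the right side tends to $0$ as $L\to\infty$.
\end{proof}

\begin{proof}[{Proof of Theorem \ref{T:C}}]
Fix $m\geq2$. For large $N$, choose $k$ with $N_{k+m-2}\leq N<N_{k+m-1}$. By \eqref{E:support}, $\alpha[n]=G_{k+m}(\be_0)[n]$ for $n<N$. Apart from at most $N_k+br^m$ points, $[0,N)$ is a union of blocks of level $k$. By Lemma \ref{L:block}, the sum of $\psi(\alpha[n])$ over the block of a word $w$ is
\[
N_k\,\widehat{\nu_k}(M_w\be_0)+O(m).
\]
Since $M_w\be_0\neq0$, this is $o(N_k)$ by Theorem \ref{T:Haar}. As $N_k\leq r^{2-m}N$, we get
\[
\limsup_{N\to\infty}\frac1N\Bigl|\sum_{0\leq n<N}\psi(\alpha[n])\Bigr|\leq r^{2-m}.
\]
Letting $m\to\infty$ shows that $\alpha=f\,\Xi^s$ is balanced. This holds for every $f\neq0$, so $\Xi^s$ is normal.
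\end{proof}

\subsection{Zeta values, gamma values and values at CM points}
Let $q-1$ divide $n$. Then $\zeta(n)$ and $\Pi_q$ are fixed by the substitutions $\theta\mapsto c\theta$, $c\in\FF_q^\times$, and by the automorphisms of $\FF_q$. Carlitz's theorem therefore gives
\begin{equation}\label{E:carlitz}
\zeta(n)\in\FF_p(\theta^{q-1})^\times\cdot\Pi_q^n,\qquad\tilde\pi^n\in\FF_p(\theta^{q-1})^\times\cdot\Pi_q^n.
\end{equation}
For $(r,b)=(q,1)$ and $y=\theta^{1-q}$, we have $y^{N_i}=\theta^{1-q^{i+1}}$, and so $\Xi=1/\Pi_q$.

\begin{proof}[{Proof of Theorem \ref{T:A}}]
By \eqref{E:carlitz} and Lemma \ref{L:Wall}, it suffices to consider $\Pi_2^{-n}$. If $n\geq3$ is odd, write $n=\sum_{l\in E}2^l$ and apply Theorem \ref{T:C} with $r=2$. If $n$ is even, then $\Pi_2^{-n}$ is a square, so the block $11$ does not occur. For $n=1$, the complexity is quadratic by \cite{Fir11}, so the series is not normal.
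\end{proof}

\begin{proof}[{Proof of Theorem \ref{T:B}}]
In each part we apply Theorem \ref{T:C} with $E=\{0,\dots,d-1\}$, so that $s=r^d-1$, and then Lemma \ref{L:Wall}. Part (i) follows from \eqref{E:carlitz}.

For (ii), take $(r,b)=(q,1)$ and $y=-1/\theta$. The product of $1+z/a$ over the monic $a$ of degree $i$ equals $1+\mathfrak b_i(z)$, where $\mathfrak b_i$ is Carlitz's $\FF_q$-linear binomial polynomial. We have $\mathfrak b_0(z)=z$ and, for $i\geq1$,
\[
\mathfrak b_i(1)=0,\qquad\mathfrak b_i(\theta z)=\theta\,\mathfrak b_i(z)+\mathfrak b_{i-1}(z)^q
\]
(see \cite[Chap.~3]{Gos96}). Hence $\mathfrak b_i(1/\theta)=y\,\mathfrak b_{i-1}(1/\theta)^q$, and by induction $\mathfrak b_i(1/\theta)=-y^{N_i}$. Thus $1/\Gamma(1/\theta)=\Xi/\theta$.

For (iii), take $(r,b)=(q^2,q+1)$ and $y=\theta^{1-q}$. Then $y^{N_i}=\theta^{1-q^{2i+1}}$, so $\Xi=\Pi_{q^2}/\Pi_q$. Since $Az_0+A=\FF_{q^2}[\theta]$ and $q^2-1$ divides $k$, we have $\mathcal E_k(z_0)=\zeta_2(k)/\zeta(k)$, where $\zeta_2$ is the zeta function of $\FF_{q^2}[\theta]$. By \eqref{E:carlitz} for $q$ and for $q^2$, this quotient lies in $\FF_p(y)^\times\cdot\Xi^k$.
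\end{proof}

\begin{proof}[{Proof of Corollary \ref{C:A}}]
By Theorem \ref{T:C}, $\Pi_q^{1-q^2}$ is normal in $\FF_p((\theta^{1-q}))$. As an element of $K_\infty$, it thus has at least $p^m$ blocks of length $(q-1)m$. On the other hand, $1/\Pi_q\in\mathcal P\subseteq\mathcal Z$ by \cite{Fir11}.
\end{proof}

\appendix
\section{Proof of Proposition \ref{P:content}}
Reduction modulo $\mathfrak p$ specializes $T$ to a non-zero element of $\overline{\FF}_p$, which we still call $T$. The identities \eqref{E:cartier} remain valid. For any $Q\in\overline{\FF}_p[X]$ of degree $d\geq1$ with $Q(0)=1$, the maps
\[
\mathcal T_a^Q:z\mapsto\cC_a(Q^{r-1}z)
\]
are linear operators on the polynomials of degree less than $d$. Call $Q$ \textit{good} if no product of these operators is zero. We must show that the reduction of $\prod_{l\in E}(1-\xi_lX)$ is good.

If $Q$ has distinct roots, then so does $Q^*$. The computation \eqref{E:basis} then shows that each $\mathcal T_a^Q$ maps a basis to a basis, so $Q$ is good. We reduce both cases to this one.

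\subsection{The case $r=2$}
We show by induction on $d$ that every $Q$ is good. If $Q$ has a repeated root, write $Q=h^2h_1$ with $\deg h=1$ and $h(0)=1$. Put $Q':=h^*h_1$, which has degree $d-1\geq1$. For $\deg z<d-1$, \eqref{E:cartier} gives
\[
\mathcal T_a^Q(h^*z)=\cC_a(h^2Q'z)=h^*\,\mathcal T_a^{Q'}(z).
\]
Since $Q'$ is good, so is $Q$.

\subsection{The case $E=\{0,\dots,d-1\}$}
The map $\xi\mapsto T\xi^r$ permutes the finite field $R/\mathfrak p$. So the reduced sequence $(\xi_l)$ is periodic, and its terms within a minimal period $n$ are distinct. Choose $1\leq d'\leq n$ with $d'\equiv d\pmod n$, and write $Q=hQ'$ with $Q':=\prod_{l<d'}(1-\xi_lX)$. Then $Q'$ has distinct roots. The factors of $h$ run through complete periods, so $h^*=h$. For $\deg z<d'$, we obtain
\[
\mathcal T_a^Q(hz)=\cC_a\bigl(h^r(Q')^{r-1}z\bigr)=h\,\mathcal T_a^{Q'}(z).
\]
Since $Q'$ is good, so is $Q$. \qed

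\end{document}
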